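# Exact Sequence Segmentation in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellman's 1961 dynamic program splits a sequence of $n$ numbers into $k$ segments of least total squared error in $O(kn^2)$ time. The known pruning methods do not improve this bound in the worst case. We give a deterministic exact algorithm that takes $O(kn\log^2 n)$ time on every input, and $O(n\log^2 n)$ time for the penalized problem. We obtain the same bounds, up to logarithmic factors, for every regular one-parameter exponential family and for the absolute, quantile and Huber losses. For vector data we give a strongly subquadratic algorithm in every fixed dimension. Two reductions show the obstacles to removing the dependence on the dimension and on $k$.

## 1. Introduction

Let $\ell_1,\dots,\ell_n:\Theta\to\mathbb R$ be loss functions, for example $\ell_t(\theta)=(x_t-\theta)^2$. For $0\le j<i\le n$ put
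$$L_{j,i}=\sum_{t=j+1}^{i}\ell_t,\qquad C(j,i)=\inf_{\theta\in\Theta}L_{j,i}(\theta).$$
We assume that every $C(j,i)$ is finite. The *$k$-segmentation problem* asks for
$$\mathrm{OPT}_k=\min_{0=t_0<t_1<\dots<t_k=n}\ \sum_{h=1}^{k}C(t_{h-1},t_h)$$
and a minimizer. The *penalized problem* minimizes $\mathrm{OPT}_k+\beta k$ over $k$. These problems are also known as multiple change-point detection, V-optimal histogram construction and one-dimensional Potts minimization.

Both reduce to the recurrence
$$F(i)=\min_{0\le j<i}\bigl(w_j+C(j,i)\bigr),\qquad i=1,\dots,n, \tag{1}$$
where the offset $w_j\in\mathbb R\cup\{+\infty\}$ may depend on $F(j)$. A **pass** computes all the values $F(i)$, with a minimizing $j$ for each.

The penalized problem is one pass, with $w_0=\beta$ and $w_j=F(j)+\beta$. The values $\mathrm{OPT}_1,\dots,\mathrm{OPT}_k$ take $k$ passes, each using the output of the previous pass as its offsets. Optimal segmentations are recovered by backtracking.

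### Previous results

The direct method takes $O(n^2)$ time per pass [3, 9, 10]. Much work accelerates it by discarding candidates $j$, including that of Rigaill [14], Killick, Fearnhead and Eckley [11], Tatti [17], Maidstone et al. [12], and the DUST method [15]. These algorithms are often fast in practice, but their worst-case bounds remain quadratic. For instance, Tatti's rule for one-parameter exponential families discards nothing on a strictly monotone sequence. For the absolute loss, Weinmann, Storath and Demaret [19] solve the penalized problem in $O(n^2)$ time.

Monotone data admit near-linear passes by matrix searching (see [8]), but the required Monge inequality fails for general data. Fast $(1+\varepsilon)$-approximations are known [7, 13, 18]. For penalized least squares on data of magnitude at most $U$, Miller, Peng, Schwartz and Tsourakakis [13] obtain additive error $\varepsilon$ in time $\tilde O(n^{4/3+\delta}\log(U/\varepsilon))$; the exponent in their preprint is $3/2$. They leave a faster exact algorithm for future work. To our knowledge, no strongly subquadratic exact algorithm has been published, even for squared error.

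### New results

We count exact arithmetic operations and comparisons, as in Bellman's bound. Randomized algorithms are always correct, and their expected running times hold for every input.

**Theorem 1.** *For a scalar parameter, a pass can be carried out exactly within the following bounds.*

* **(a)** *Weighted squared error: deterministic time $O(n\log^2 n)$.*
* **(b)** *Absolute, quantile and Huber losses, and more generally continuous convex losses on a compact interval, each with $O(1)$ polynomial pieces of degree at most two: deterministic time $O(n\log^4 n)$.*
* **(c)** *Any regular one-parameter exponential family, $\ell_t(\theta)=A(\theta)-x_t\theta$: expected time $O(n\log^3 n)$. Here evaluating $A$, $A'$ or the convex conjugate $A^*$ counts as one operation. No root finding is needed.*

*The penalized problem is solved within these bounds, and $k$-segmentation within $k$ times these bounds.*

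Part (c) includes the Bernoulli, binomial, Poisson, exponential and fixed-shape gamma models. It follows from Proposition 9, which does not require convexity.

The next theorem addresses vector data, the case left open in [17].

**Theorem 2.** *Consider squared error for data in $\mathbb R^d$.*

* **(a)** *For fixed $d\ge2$ and $\varepsilon>0$, a pass takes expected time $O(n^{2-2/(e+1)+\varepsilon})$, where $e=\lfloor(d+3)/2\rfloor$. For $d=2$ this is $O(n^{4/3+\varepsilon})$.*
* **(b)** *Assuming the Strong Exponential Time Hypothesis (SETH), computing $\mathrm{OPT}_3$ requires time $n^{2-o(1)}$ for some $d=2^{O(\log^*n)}$, even with $O(\log n)$-bit entries.*

**Theorem 3.** *Suppose $\mathrm{OPT}_1,\dots,\mathrm{OPT}_k$ can be computed in time $\mathcal T(n,k)$ for scalar squared error. Then for every $1\le\kappa\le N$, the $(\min,+)$-convolution of two sequences of $N$ polynomially bounded integers can be computed in time*
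$$\tilde O\bigl((N/\kappa)\,(N+\mathcal T(O(N),8\kappa))\bigr).$$

So computing all $k$ optimal costs in near-linear time, independently of $k$, would give a near-linear algorithm for $(\min,+)$-convolution. That problem has only recently been solved in strongly subquadratic time [2].

### The main idea

Fix a set of candidates $j$ and view their costs as functions of $\theta$. Their lower envelope has linearly many pieces, as Rigaill [14] showed. Functional pruning scans these pieces after every observation, which takes quadratic time in total.

However, a new observation adds the same convex function to every piece. A piece that reaches the lower convex hull of the envelope therefore stays there. If time is run *backwards*, pieces only leave the hull, and the best remaining piece can be found by binary search. Section 3 implements this with local tests, in the style of sweeps for the medial axis of a convex polygon.

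Throughout, $\log N$ means $\log_2(2N)$. No general-position assumption is made.

## 2. Blocks and envelopes

A **block of size $N$** consists of nonempty index sets $J,T$ with $|J|,|T|\le N$ and $\max J<\min T$, together with known finite offsets $w_j$ for $j\in J$. Solving the block means computing
$$G(i)=\min_{j\in J}\bigl(w_j+C(j,i)\bigr)\qquad(i\in T)$$
with minimizers. We use the standard dyadic decomposition [4].

**Lemma 4.** *If blocks of size $N$ can be solved in time $B(N)\ge N$, then a pass takes time $O\bigl(\sum_b\lfloor n/b\rfloor B(b)\bigr)$, where $b$ ranges over the powers of two up to $n$.*

*Proof.* For $m=1,\dots,n$, let $b$ be the largest power of two dividing $m$. Solve the block with
$$J=[m-b,m-1],\qquad T=[m,\min(n,m+b-1)],$$
omitting indices with infinite offsets and skipping the block if none remain. Keep the best value found for each $i$.

Given $j<i$, choose $m\in(j,i]$ divisible by the largest power of two, say $b$. The numbers $m\pm b$ are divisible by $2b$, so they lie outside $(j,i]$. Hence block $m$ contains the pair $(j,i)$.

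By induction, $F(i)$ is final after step $i$, and every offset is known before it is needed. Each $b$ occurs at most $\lfloor n/b\rfloor$ times. ∎

In Sections 2–4, $\Theta$ is an interval. A *sublevel set* is a set of the form $\{\theta\in\Theta:L_{j,i}(\theta)<c\}$. We assume that each is a union of at most $\sigma$ intervals, where $\sigma$ is a constant. Convex losses have $\sigma=1$. The **basic operations** are:

1. Compute $C(j,i)$.
2. List the intervals of a sublevel set, possibly with symbolic endpoints, or compare two such endpoints.

Let $\lambda(N)$ be the maximum length of a Davenport–Schinzel sequence of order $2\sigma$ on $N$ symbols. Such a sequence has no equal neighbours and no alternating subsequence $abab\cdots$ of length $2\sigma+2$. It is known that $\lambda(N)=2N-1$ for $\sigma=1$, and that $\lambda(N)=O(N\log^*N)$ for fixed $\sigma$ [16]. Concatenation shows that $\lambda$ is superadditive.

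**Lemma 5.** *Let $f_1,\dots,f_N$ be functions on $\Theta$ such that $\{f_a<f_b\}$ is a known sublevel set whenever $a<b$. Label each $\theta$ by the largest index attaining $\min_af_a(\theta)$. Then $\Theta$ splits into at most $\lambda(N)$ nonempty intervals of constant label. This partition, called the envelope, can be computed with $O(\lambda(N)\log N)$ operations. Two envelopes can be merged with a number of operations linear in their sizes.*

*Proof.* For $a<b$, points labelled $a$ lie in $\{f_a<f_b\}$ and points labelled $b$ lie outside it. Membership in this set changes at most $2\sigma$ times along $\Theta$. So the successive labels form a Davenport–Schinzel sequence of order $2\sigma$.

To merge two envelopes, overlay the partitions, split each cell by the sublevel set comparing its two labels, and fuse neighbours with equal labels. Divide and conquer gives the stated bound. ∎

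We call the intervals *pieces*. A piece may be a single point, and we record whether each endpoint belongs to it.

For a block and $t\in T$, define
$$Q_t(\theta)=\min_{j\in J}\bigl(w_j+L_{j,t}(\theta)\bigr).$$
For $j<j'$, the inequality $w_j+L_{j,t}<w_{j'}+L_{j',t}$ is equivalent to $L_{j,j'}<w_{j'}-w_j$, which does not involve $t$. Lemma 5 therefore gives pieces $I_1<\dots<I_s$, with $s\le\lambda(N)$, and labels $j_1,\dots,j_s$ such that
$$Q_t=w_{j_p}+L_{j_p,t}\ \text{ on }I_p,\qquad\text{for every }t\in T.$$
Put $v_p(t)=\inf_{I_p}Q_t$. Then
$$v_p(t)\ge w_{j_p}+C(j_p,t)\ge G(t),\qquad \min_pv_p(t)=G(t). \tag{2}$$
To solve the block, it suffices to find for each $t$ a piece minimizing $v_p(t)$.

## 3. Convex losses

In this section $\Theta$ is compact and the losses are continuous and convex. For the squared, absolute, quantile and Huber losses, restricting to $[\min_t x_t-1,\max_t x_t+1]$ changes no segment cost.

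### 3.1 Exposed pieces

For $y\in\mathbb R$, define
$$v_p(t,y)=\inf_{\theta\in I_p}\bigl(Q_t(\theta)-y\theta\bigr),$$
so that $v_p(t,0)=v_p(t)$. A triple of pieces $p<q<r$ is **exposed at time $t$** if
$$v_q(t,y)<\min\{v_p(t,y),v_r(t,y)\}\quad\text{for some }y\in\mathbb R.$$
Otherwise it is **hidden** at time $t$.

**Lemma 6.** *Suppose $(p,q,r)$ is exposed at time $t$. Then:*

* **(i)** *it is exposed at every time $t'>t$;*
* **(ii)** *$v_q(t,y')<\max\{v_p(t,y'),v_r(t,y')\}$ for every $y'\in\mathbb R$.*

*Proof.* There are $y\in\mathbb R$ and $\theta_0\in I_q$ with
$$Q_t(\theta_0)-y\theta_0<\min\{v_p(t,y),v_r(t,y)\}. \tag{3}$$
The point $\theta_0$ lies strictly to the right of every point of $I_p$ and strictly to the left of every point of $I_r$. In particular, it is interior to $\Theta$.

(i) We have $Q_{t'}=Q_t+L_{t,t'}$, and $L_{t,t'}$ is convex. Choose a supporting line at $\theta_0$, so that $L_{t,t'}(\theta)\ge g\theta+c$ for all $\theta$, with equality at $\theta_0$. Then
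$$Q_{t'}(\theta)-(y+g)\theta\ \ge\ Q_t(\theta)-y\theta+c,$$
again with equality at $\theta_0$. Replacing $(t,y)$ by $(t',y+g)$ thus adds exactly $c$ to the left side of (3) and at least $c$ to the right side.

(ii) Suppose $y'\ge y$. Since $\theta<\theta_0$ on $I_p$,
$$v_p(t,y')\ge v_p(t,y)-(y'-y)\theta_0>Q_t(\theta_0)-y'\theta_0\ge v_q(t,y').$$
If $y'\le y$, the same argument applies with $r$ in place of $p$. ∎

### 3.2 The backward sweep

**Proposition 7.** *A block of size $N$ with convex losses can be solved deterministically with $O(N\log N)$ basic operations, exposure tests and comparisons of values $v_p(t)$, and $O(N\log N)$ further time.*

*Proof.* Compute the $s\le2N-1$ pieces. Store them in order in a doubly linked list, with a balanced search tree on the list.

Each piece $q$ with two current neighbours $p,r$ has an *alarm* $\tau(q)$. This is the largest $t\in T$ at which $(p,q,r)$ is hidden, or $-\infty$ if there is none. By Lemma 6(i), the triple is hidden at exactly the times $t\le\tau(q)$ in $T$. Binary search therefore finds $\tau(q)$ with $O(\log N)$ exposure tests. Keep the alarms in a priority queue.

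Process the times $t\in T$ in **decreasing** order:

1. While some piece $q$ has $\tau(q)\ge t$, delete $q$ and recompute the alarms of its neighbours. The first and last pieces have no alarm.
2. Find the first piece $p$ that either is last or satisfies $v_p(t)\le v_{\mathrm{next}(p)}(t)$. Output $j_p$ and $w_{j_p}+C(j_p,t)$.

*Deletions are safe.* Suppose $q$ is deleted at time $t$, when its neighbours are $p,r$. The triple is hidden at every $t'\le t$. Taking $y=0$ gives $v_q(t')\ge\min\{v_p(t'),v_r(t')\}$. So the deletion does not change the minimum over the list at any time still to be answered.

*Step 2 is a binary search.* After step 1, every consecutive triple $(p,q,r)$ is exposed at time $t$. By Lemma 6(ii) with $y'=0$,
$$v_p(t)\le v_q(t)\quad\Longrightarrow\quad v_q(t)<v_r(t).$$
Hence the condition in step 2 is false on an initial part of the list and true on the rest. The first piece satisfying it minimizes $v_p(t)$, and the search tree finds that piece with $O(\log N)$ comparisons. By (2), the output is correct.

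*Cost.* There are at most $s$ deletions, $3s$ alarm computations and $N$ searches. Each takes $O(\log N)$ operations. ∎

### 3.3 Proof of Theorem 1(a) and (b)

We first make the exposure test explicit. Fix $t$, a triple $p<q<r$ and a point $\theta_0\in I_q$. The function $v_p(t,y)+y\theta_0$ is nondecreasing in $y$ and tends to $-\infty$ as $y\to-\infty$. The function $v_r(t,y)+y\theta_0$ is nonincreasing and tends to $-\infty$ as $y\to+\infty$. Both are finite and concave, hence continuous. So
$$\phi(y)=v_p(t,y)-v_r(t,y)$$
is continuous and nondecreasing, and it has a zero. For any zero $y^*$, the definition of exposure and Lemma 6(ii) give
$$(p,q,r)\text{ is exposed at }t\iff v_q(t,y^*)<v_p(t,y^*). \tag{4}$$

**Squared error.** Let $\ell_t(\theta)=\omega_t(x_t-\theta)^2$ with $\omega_t>0$. The coefficients of $L_{j,i}$ are differences of prefix sums. Each endpoint of a piece is an endpoint of $\Theta$ or a root of one known quadratic.

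The minimizer defining $v_p(t,y)$ is an affine function of $y$, clipped to the closure of $I_p$. Thus $v_p(t,\cdot)$ has at most three polynomial pieces, each of degree at most two. Every operation in Proposition 7, including (4), therefore takes $O(1)$ arithmetic operations and square roots.

The square roots occur only within sign tests of constant-size expressions, so repeated squaring eliminates them. Hence $B(N)=O(N\log N)$, and Lemma 4 proves (a).

**Piecewise quadratic losses.** Sort the $O(n)$ knots of all the losses and build a balanced tree on them. In version $i$ of this tree, each node stores the total jump in the polynomial coefficients of $\ell_1+\dots+\ell_i$ over the knots in its subtree. Path copying builds all versions in $O(n\log n)$ time. Also store prefix sums of the leftmost polynomials of the losses.

Descend versions $i$ and $j$ together. In $O(1)$ time per visited knot, this gives the polynomials representing $L_{j,i}$ on both sides of the knot. By convexity, $O(\log n)$ time then suffices to evaluate $L_{j,i}$, to minimize $L_{j,i}(\theta)-y\theta$ on an interval, or to find a sublevel set.

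It remains to find $y^*$. The breakpoints of $v_p(t,\cdot)$ are among the one-sided derivatives of $L_{j_p,t}$ at the knots and at the ends of $I_p$. These derivatives are in sorted order by convexity. Binary search among them, computing the sign of $\phi$ in $O(\log n)$ time at each step, and do the same for $r$.

Either we meet a zero, or we obtain an interval that contains a zero and on which $\phi$ is a single known polynomial of degree at most two. So an exposure test takes $O(\log^2n)$ time, and square roots are eliminated as before. Hence $B(N)=O(N\log N\log^2n)$, and Lemma 4 proves (b). ∎

**Remark (online computation).** For unweighted squared error, $Q_t-Q_m$ is $(t-m)\theta^2$ plus an affine function. Adding an affine function does not affect exposure. The deletions in block $m$ can therefore be computed before $x_{m+1},x_{m+2},\dots$ arrive, and then undone as time advances. The algorithm thus outputs $F(i)$ upon reading $x_i$, in $O(\log^2n)$ amortized time per observation.

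## 4. General one-parameter models

For a Poisson model, the exposure test involves a transcendental equation. For a nonconvex loss, Lemma 6(i) can fail. We avoid both difficulties at the cost of one logarithm, using random sampling in the manner of Clarkson and Shor [6].

**Lemma 8.** *Consider a block of size $N$ and $s$ objects $p$, with labels $j_p\in J$ and values $v_p(i)$ satisfying (2). Suppose that, for any subset $R$ of the objects and any thresholds $(c_i)_{i\in T}$, the $K$ pairs $(p,i)\in R\times T$ with $v_p(i)<c_i$ can be listed in time $O(X+KY)$, where $X\ge s+N$ and $Y\ge1$. Then the block can be solved in expected time $O((X+NY)\log s)$.*

*Proof.* Order the objects at random, and let $R_h$ consist of the first $\min(2^h,s)$ of them. Initially set $c_i=w_{j_p}+C(j_p,i)$, where $p$ is the first object.

In round $h=1,2,\dots$, list the pairs for $R_h$. Then, for each listed pair $(p,i)$, replace $c_i$ by $\min\{c_i,w_{j_p}+C(j_p,i)\}$ and record the minimizing label. By (2) and induction, after round $h$ we have
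$$G(i)\le c_i\le\min_{p\in R_h}v_p(i).$$
So $c_i=G(i)$ after $O(\log s)$ rounds.

If $(p,i)$ is listed in round $h$, then $p\in R_h\setminus R_{h-1}$ and $v_p(i)<v_{p'}(i)$ for all $p'\in R_{h-1}$. For a fixed $i$ and a fixed position of $p$ in the order, this has probability at most $1/(|R_{h-1}|+1)$, by symmetry. There are at most $|R_{h-1}|$ such positions. Hence each round lists at most $N$ pairs in expectation. ∎

**Proposition 9.** *If every sublevel set is a union of at most $\sigma=O(1)$ intervals, a pass takes expected time $O(\lambda(n)\log^3n)$, counting basic operations at unit cost.*

*Proof.* We apply Lemma 8 to the pieces of a block. Given thresholds, put $g_i=L_{0,i}-c_i$. Say that $p$ *conflicts* with $i$ if $v_p(i)<c_i$. Equivalently,
$$g_i(\theta)<L_{0,j_p}(\theta)-w_{j_p}\quad\text{for some }\theta\in I_p, \tag{5}$$
where $L_{0,0}=0$.

For $i<i'$ we have $\{g_{i'}<g_i\}=\{L_{i,i'}<c_{i'}-c_i\}$. So Lemma 5 applies to the functions $g_i$, taken in decreasing order of $i$. Build a balanced binary tree with leaf set $T$. At each node $u$, compute the envelope $E_u$ of the functions at the leaves below $u$. The total size and construction time are $O(\lambda(N)\log N)$.

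The right side of (5) does not depend on $i$. Therefore $p$ conflicts with some leaf below $u$ if and only if some piece $I'$ of $E_u$, with label $i$, satisfies
$$I_p\cap I'\cap\{L_{j_p,i}<c_i-w_{j_p}\}\ne\varnothing.$$
For a given pair $I_p,I'$, this test takes $O(1)$ basic operations. The intervals $I_p$ are disjoint, as are the pieces of $E_u$. One simultaneous scan thus tests a sorted list of $z$ pieces against $u$ in time $O(z+|E_u|)$.

Start with the sorted list $R$ at the root. At each node, pass to both children the pieces that conflict with some leaf below that node. At the leaves, report the conflicts. Each piece passed down from a node can be charged to a conflicting pair below that node, so the lists at non-root nodes have total length $O(K\log N)$.

Thus $X=O(\lambda(N)\log N)$ and $Y=O(\log N)$. Lemma 8 gives $B(N)=O(\lambda(N)\log^2N)$. Lemma 4 and the superadditivity of $\lambda$ complete the proof. ∎

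### Proof of Theorem 1(c)

In a regular exponential family, the natural parameter space $\Theta$ is an open interval. The log-partition function $A$ is smooth and strictly convex, and it tends to $+\infty$ at any finite end of $\Theta$. The ends of $\Theta$ and of $A'(\Theta)$ are constants of the model. Since $\sigma=1$, it suffices to implement the basic operations in $O(1)$ time.

If $\mu$ is the mean of $x_{j+1},\dots,x_i$, then $C(j,i)=-(i-j)A^*(\mu)$. Every sublevel set has the form
$$U_f=\{f<0\},\qquad f(\theta)=A(\theta)-\mu\theta-c.$$
This is an open interval, and it is nonempty exactly when $A^*(\mu)+c>0$.

A nonempty $U_f$ reaches the left end of $\Theta$ exactly when $\mu\le\inf A'$. Indeed, in that case $f$ is increasing, and otherwise $f$ tends to $+\infty$ at that end. The right end is symmetric.

All remaining endpoints are zeros of $f$ in $\Theta$. We store them symbolically, as the left or right endpoint of $U_f$. By strict convexity, the signs of $f(\theta_0)$ and $f'(\theta_0)$ locate any given $\theta_0\in\Theta$ relative to them.

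It remains to compare such a zero $\xi$ of $f$ with such a zero $\xi'$ of another function $g$ of the same form. The case $f=g$ is immediate. Otherwise $g-f$ is a nonzero *affine* function. If it vanishes at some $\theta_0\in\Theta$, compare both $\xi$ and $\xi'$ with $\theta_0$. This settles their order unless they lie strictly on the same side of $\theta_0$.

In every remaining case, $g-f$ has the same known, nonzero sign at $\xi$ and at $\xi'$. By symmetry, suppose the sign is positive. Then $f(\xi')<g(\xi')=0$, so $\xi'\in U_f$. Hence $\xi<\xi'$ if $\xi$ is the left endpoint of $U_f$, and $\xi>\xi'$ otherwise. ∎

## 5. Vector data: proof of Theorem 2

Write $S_i=\sum_{t\le i}x_t$ and $Z_i=\sum_{t\le i}\|x_t\|^2$. Then
$$C(j,i)=Z_i-Z_j-\frac{\|S_i-S_j\|^2}{i-j}.$$
Call the subtracted term the *gain* of the segment. The cost of a segmentation is $Z_n$ minus its total gain.

**(a)** We use the linearization of Miller et al. [13], extended to vectors. Put $\alpha_j=w_j-Z_j$ and $\gamma_i=c_i-Z_i$. For $j<i$, the inequality $w_j+C(j,i)<c_i$ is equivalent to
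$$\gamma_i\,j+i\,\alpha_j+2\langle S_i,S_j\rangle-\bigl(j\alpha_j+\|S_j\|^2\bigr)<i\gamma_i+\|S_i\|^2.$$
This says that the point $(j,\alpha_j,S_j,j\alpha_j+\|S_j\|^2)\in\mathbb R^{d+3}$ lies in a halfspace determined by $i$ and $c_i$.

Agarwal and Matoušek [1] show that, for $N\le M\le N^e$, any $N$ points in $\mathbb R^{d+3}$ can be preprocessed in time $O(M^{1+\varepsilon})$ so that the $K$ points in a query halfspace are reported in time $O(NM^{-1/e}\log N+K)$.

Take $M=N^{2e/(e+1)}$. Apply Lemma 8 with the indices $j\in J$ as objects and $v_j(i)=w_j+C(j,i)$, and then apply Lemma 4. Rescaling $\varepsilon$ gives the stated bound.

**(b)** Given $a_1,\dots,a_N,b_1,\dots,b_N\in\mathbb Z^D$ with $O(\log N)$-bit entries, consider computing $\max_{j,l}\langle a_j,b_l\rangle$. Chen [5] proved that, under SETH, this requires time $N^{2-o(1)}$ for some $D=2^{O(\log^*N)}$. By binary search, it suffices to decide whether the maximum exceeds a given polynomially bounded $\tau\in\mathbb Z+\frac12$.

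Let $u_j$ and $u'_j$ be the unit vectors in the directions $(1,\delta^2\tau,\delta a_j)$ and $(0,1,-\delta b_j)$. Choose an inverse-polynomial $\delta>0$ small enough that all $\langle u_j,u_l\rangle$ and $\langle u'_j,u'_l\rangle$ are at least $1-1/(4N)$. Note that $\langle u_j,u'_l\rangle$ has the sign of $\tau-\langle a_j,b_l\rangle$.

Put $n=2N+1$ and $\rho_j=\sqrt{j(n-2j)}$. Define data in $\mathbb R^{D+3}$ through their prefix sums:
$$S_0=S_n=0,\qquad S_j=(j,\rho_ju_j),\qquad S_{n-j}=(j,\rho_ju'_j)\qquad(1\le j\le N).$$
Then $\|S_t\|^2=t(n-t)$ for all $t$. The segmentation with cuts $j<i$ has gain
$$(n-j)+\frac{\|S_i-S_j\|^2}{i-j}+i=2n+\frac{2\Delta}{i-j},\qquad\text{where }\Delta=j(n-i)-\langle S_j,S_i\rangle.$$

If $j<i\le N$, then
$$\Delta=j(n-2i)-\rho_j\rho_i\langle u_j,u_i\rangle\le\rho_j\rho_i\bigl(\sqrt{j/i}-\langle u_j,u_i\rangle\bigr)\le-\frac1{4N},$$
because $\sqrt{j/i}\le1-1/(2N)$ and $\rho_j\rho_i\ge1$. The case $N<j<i$ is symmetric. Finally, if $j\le N$ and $i=n-l$ with $l\le N$, then $\Delta=-\rho_j\rho_l\langle u_j,u'_l\rangle$.

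So the best gain exceeds $2n$ exactly when some $\langle a_j,b_l\rangle$ exceeds $\tau$. Every gain differs from $2n$ by at least an inverse polynomial, so rounding the data to $O(\log N)$ bits preserves the answer. ∎

## 6. The factor $k$: proof of Theorem 3

For polynomially bounded integers $B_0,\dots,B_M$ and $1\le h\le M$, put
$$W_h=\max_{0\le r\le M-h}(B_{r+h}-B_r).$$

**Step 1: a sequence of length $O(M)$ for which $\mathrm{OPT}_{4h}$ determines $W_h$.**

Let $\eta=0.01$, and choose an inverse-polynomial $\delta>0$ with $|\delta B_r|\le\eta/10$ for all $r$. Set
$$D_{2r}=\delta B_r,\qquad D_{2r-1}=\delta B_r+\eta,\qquad z_s=\sqrt{1+D_s-D_{s-1}}\quad(1\le s\le2M).$$
The data consist of $1000$ zeros, then $z_1,-z_1,\dots,z_{2M},-z_{2M}$, then $1000$ zeros.

All prefix sums lie in $[0,\sqrt{1.012}]$, so a segment of length $m$ gains at most $1.012/m$. The first and last segments together gain less than $0.003$, since each has sum zero or length above $1000$. By telescoping, a run of $m$ consecutive nonzero singleton segments gains at most $m+0.024$.

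Consider a segmentation into $4h$ segments. If $g\ge1$ of its $4h-2$ inner segments are not nonzero singletons, its gain is at most
$$(4h-2-g)+0.024(g+1)+0.506g+0.003<4h-2.$$
Otherwise the inner segments form a window of $4h-2$ nonzero entries. Let $u$ be the number of nonzero entries before the window.

* If $u=4r$, the outer segments have sum zero. The gain is $4h-2+2\eta+2\delta(B_{r+h}-B_r)$, which is at least $4h-2+1.6\eta$. The possible values of $r$ are exactly $0,\dots,M-h$.
* If $u\equiv2\pmod4$, the outer segments again have sum zero, and the gain is at most $4h-2-1.6\eta$.
* If $u$ is odd, the window's gain is the average of the gains for $u-1$ and $u+1$, so it is at most $4h-2+0.4\eta$. The outer segments add less than $0.3\eta$.

The optimal gain is therefore $4h-2+2\eta+2\delta W_h$. The integer $W_h$ can still be recovered after rounding the data to $O(\log M)$ bits.

**Step 2: convolution from the values $W_h$.**

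After negating and shifting the input, we must compute $\max_{p+q=m}(a_p+b_q)$ for every $m$, where $0\le a_p,b_q<H$ and $0\le p,q<N$.

Fix a range $m_0\le m<m_0+\kappa$. For each multiple $p_0$ of $\kappa$ in $[0,N)$, put $q_0=m_0-p_0-\kappa$ and append to $B$, in order:

* the values $-(a_p+H)$ for $p=p_0+\kappa-1,\dots,p_0$;
* the values $b_q+H$ for $q=q_0,\dots,q_0+2\kappa-1$;
* $2\kappa$ zeros.

Entries whose indices are out of range are replaced by $0$. The total length is $O(N)$.

Every valid pair $(p,q)$ with $p+q=m$ occurs within one group, at distance $h=m-m_0+\kappa+1\le2\kappa$. Conversely, an $a$-entry followed at this distance by a $b$-entry belongs to the same group and has $p+q=m$. Such a pair has difference $2H+a_p+b_q$, and every other pair at this distance has difference less than $2H$. Hence
$$W_h=2H+\max_{p+q=m}(a_p+b_q).$$
One segmentation instance with $n=O(N)$ and $k=8\kappa$ thus yields $\kappa$ entries of the convolution, and $O(N/\kappa)$ instances yield all of them. ∎
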